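\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}

\title{Simple central zeros for quadratic twists by primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a cuspidal automorphic representation of $\GL(2)$ over $\Q$ with trivial central character. We prove that its twist by the Legendre symbol modulo $p$ has a simple central zero for a set of primes $p$ of positive lower logarithmic density, whenever the root number allows it. It follows that every elliptic curve over $\Q$ has a twist of rank one by $p$ or $-p$ for such a set of primes. This proves, in logarithmic density, the positive rank half of a conjecture of Silverman.
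\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the result}

In a natural family of $L$-functions, most members should vanish at the central point to the least order compatible with their functional equation. For the quadratic twists of an elliptic curve this is Goldfeld's conjecture. It has direct arithmetic content, since a simple central zero forces the Mordell--Weil group to have rank one \cite{GZ,Kol}. We study the following question: is the central zero still simple, with positive frequency, when the twisting character is required to have prime conductor?

Write $E^{(d)}$ for the quadratic twist by $d$ of an elliptic curve $E$. With no restriction on $d$, the basic result is due to \cite{BFH} and \cite{MM}, combined with modularity \cite{BCDT}.

\begin{thm}[Bump--Friedberg--Hoffstein, Murty--Murty]
For every elliptic curve $E$ over $\Q$, there are infinitely many fundamental discriminants $d$ such that $E^{(d)}$ has analytic rank one.
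\end{thm}

The full conjecture of Goldfeld has recently been announced in \cite{OA}, building on \cite{Smith}. Such density statements carry no information about a set of twists of density zero. Among these thin sets, infinitely many twists of rank one have been found in the sums of two squares \cite{HS} and in the values of a genus of binary quadratic forms \cite{WZ}, following \cite{Munshi}. For the primes, which are thinner still, we have the following expectation, see \cite{OS} and \cite[Conjecture 1.1]{KLb}.

\begin{conj}[Silverman]\label{conj}
Let $E$ be an elliptic curve over $\Q$. For a positive proportion of primes $p$, one of $E^{(p)}$ and $E^{(-p)}$ has rank zero. For a positive proportion of primes $p$, one of them has positive rank.
\end{conj}

The second half has been proved for various classes of curves by $2$-adic arguments with Heegner points \cite{CLTZ,KLa,KLb}. On the analytic side, non-vanishing in such families has been studied under the generalized Riemann hypothesis \cite{GaoZhao}. In degree one there is an unconditional result \cite{BP}. Let $\chi_p=(\frac{\cdot}{p})$ be the Legendre symbol modulo an odd prime $p$.

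\begin{thm}[Baluyot--Pratt]
We have $L(\frac12,\chi_p)\neq0$ for more than nine percent of the primes $p\equiv1 \pmod 8$.
\end{thm}

In that theorem the central value is a sum of length $\sqrt p$, and there is ample room to insert an upper bound sieve. In degree two the length is $p$, which leaves no room at all. Our aim is to overcome this obstruction.

Let $\pi$ be a cuspidal automorphic representation of $\GL(2)$ over $\Q$, with trivial central character and conductor $q$. Let $S$ be a finite set of primes containing those dividing $2q$. We call \emph{class} the set of primes $p\notin S$ for which $\chi_p(-1)$ and the $\chi_p(\ell)$, for $\ell\in S$, take prescribed values. The root number of $\pi\otimes\chi_p$ is constant on a class. Here is our main theorem, in which $L$ denotes the finite part of the $L$-function.

\begin{thm}\label{thm:main}
Let $\pi$ be as above, and let $\cC$ be a class on which the root number is $-1$. There is a constant $c>0$ such that, for every $\varepsilon>0$ and every large enough $X$,
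\begin{equation}
\sum_{\substack{p\in\cC,\ X<p\leqslant X^2\\ L'(1/2,\,\pi\otimes\chi_p)\,\geqslant\,(\log p)^{1/2-\varepsilon}}}\frac1p\geqslant c.
\end{equation}
In particular, the primes $p\in\cC$ for which $L(s,\pi\otimes\chi_p)$ has a simple zero at $s=\frac12$ have positive lower logarithmic density.
\end{thm}

A few comments are in order.
\begin{itemize}
\item[(i)] The result is unconditional. It covers holomorphic newforms of any even weight and any level, as well as Maass forms.
\item[(ii)] The exponent $\frac12$ is the one predicted for a typical twist by random matrix theory \cite{KeS}.
\item[(iii)] By positive lower logarithmic density we mean that the sum of $(\log p)/p$ over these primes up to $x$ is $\gg\log x$. The theorem also gives positive lower Dirichlet density and positive upper natural density. We do not prove that the lower natural density is positive: Theorem \ref{thm:sieve} below needs a long range of primes.
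\item[(iv)] The proof uses the fact that the weight in the approximate functional equation for $L'$ is small on the longest terms. It does not apply to the central values themselves, and says nothing about the first half of Conjecture \ref{conj}.
\end{itemize}

\subsection{Consequence for elliptic curves}

A holomorphic form always has a class with root number $-1$. We obtain the second half of Conjecture \ref{conj}, in logarithmic density, with no assumption on the curve. Put $p^*=\chi_p(-1)p$.

\begin{thm}\label{thm:ec}
Let $E$ be an elliptic curve over $\Q$. For a set of primes $p$ of positive lower logarithmic density, $E^{(p^*)}$ has analytic rank one, Mordell--Weil rank one and finite Tate--Shafarevich group.
\end{thm}

\subsection{Outlook of the proof}

The quadratic large sieve of \cite{HB95} loses a factor $X^\varepsilon$. This loss was removed in \cite{XLi} for the coefficients of a modular form, and the inequality on dyadic ranges is the subject of the recent preprint \cite{dyadic}. We need an inequality for arbitrary coefficients which also gains the density of the primes. It is proved in Section \ref{sec:sieve}. From now on $\sum^\flat$ denotes a sum over positive squarefree integers, $p$ an odd prime, and $\ell$ any prime.

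\begin{thm}\label{thm:sieve}
For $1\leqslant N\leqslant Y$ and all complex numbers $a_n$ we have, with an absolute constant,
\begin{equation}
\sum_{Y<p\leqslant Y^2/N}\frac1p\,\bigg|\sumf_{n\leqslant N}a_n\chi_p(n)\bigg|^2\ll\sumf_{n\leqslant N}|a_n|^2.
\end{equation}
\end{thm}

For $N=Y^{1-\delta}$ with $\delta>0$ fixed, the total weight of the primes is $\asymp1$ and the bound is optimal. No sieve weights appear in the proof. The gain comes from the sign of a secondary term in Poisson summation.

Let $T=\log X$. We cut the approximate functional equation into pieces where $\log(p/n)\asymp R$, for dyadic $R\leqslant T$. Such a piece has weight $R$, against $T$ for the main term. This advantage of the derivative was exploited in \cite{Munshi}. Following the use of Euler products of varying lengths in \cite{Harper,RS}, we compare the piece with the Euler product over the primes up to about $e^R$. That product is typically larger than the full one by $(T/R)^{1/2}$. Theorem \ref{thm:sieve}, applied directly, loses another $(T/R)^{1/2}$. Together these two factors cancel the advantage exactly, so the primes are a borderline case.

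In Section \ref{sec:fact} we get past this by writing the remaining Euler product as a square, a device familiar from the study of fractional moments \cite{HB81}. Applying Theorem \ref{thm:sieve} to the square root replaces the second loss by essentially $(T/R)^{1/4}$. In Section \ref{sec:moll} we deduce that $L'(\frac12,\pi\otimes\chi_p)$, divided by a short Euler product, is close to a sum $\cM(p)$ of length $pX^{-\theta}$, outside an exceptional set which we control. The first two moments of $\cM(p)$ are estimated in Section \ref{sec:moments}, and the theorems follow.

\section{Background}

Implied constants, and constants called $c$ and $C$, may depend on $\pi$ and $\cC$, except in Section \ref{sec:sieve} where they are absolute.

\subsection{$L$-functions}

For $p\nmid q$ we have
\begin{equation}
L(s,\pi\otimes\chi_p)=\sum_n\frac{\lambda(n)\chi_p(n)}{n^s}=\prod_\ell L_\ell(s),\qquad
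L_\ell(s)=\Big(1-\frac{\alpha_\ell\chi_p(\ell)}{\ell^{s}}\Big)^{-1}\Big(1-\frac{\beta_\ell\chi_p(\ell)}{\ell^{s}}\Big)^{-1}.
\end{equation}
The $\lambda(n)$ are real, and $\alpha_\ell\beta_\ell$ is $1$ for $\ell\nmid q$ and $0$ otherwise. By \cite{KiS},
\begin{equation}\label{KS}
|\alpha_\ell|,\,|\beta_\ell|\leqslant\min\big(\ell^{7/64},\,1+|\lambda(\ell)|\big).
\end{equation}
The twist has conductor $qp^2$. Its archimedean factor $L_\infty(s)$ depends only on $\chi_p(-1)$, and its root number only on $\chi_p(-1)$ and $\chi_p(q)$. In the holomorphic case the root number is $\varepsilon(\pi)\chi_p(-q)$.

Put $\gamma(s)=q^{s/2}L_\infty(\frac12+s)/L_\infty(\frac12)$. By \cite{KiS} it is holomorphic for $\Re s>-\frac13$, and it decays exponentially in vertical strips. For $p\in\cC$ the function $\gamma(s)p^sL(\frac12+s,\pi\otimes\chi_p)$ is entire and odd. Integrating it against $s^{-2}$ on the lines $\Re s=\pm2$ gives
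\begin{equation}\label{afe}
\tfrac12L'\big(\tfrac12,\pi\otimes\chi_p\big)=\sum_n\frac{\lambda(n)\chi_p(n)}{\sqrt n}\,w\Big(\log\frac pn\Big),\qquad
w(r)=\frac1{2\pi i}\int_{(2)}\gamma(s)e^{rs}\frac{ds}{s^2}.
\end{equation}
Let $c_0=\gamma'(0)$, a real number. Moving the contour shows that $w(r)\ll_A e^{Ar}$ for $r\leqslant0$ and every $A>0$, and that $w(r)-r-c_0\ll e^{-r/4}$ for $r\geqslant0$. The same bounds hold for the derivatives of these functions.

\subsection{Sums over primes}

The prime number theorem for $\pi\times\pi$ \cite{LY}, with prime powers removed by \eqref{KS}, gives for $x\geqslant2$
\begin{equation}\label{pnt}
\sum_{\ell\leqslant x}\lambda(\ell)^2\log\ell=x+O\Big(\frac x{\log^2x}\Big),\qquad
\sum_{\ell\leqslant x}\frac{\lambda(\ell)^2}\ell=\log\log x+c_\pi+O\Big(\frac1{\log^2x}\Big).
\end{equation}
The same holds with $1$ in place of $\lambda(\ell)^2$ and another constant. Splitting at $\log\ell=R/|\tau|$, we deduce for $R\geqslant1$ and $\tau\in\R$ that
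\begin{equation}\label{min}
\sum_{\ell\leqslant e^R}\frac{1+\lambda(\ell)^2}{\ell}\min\Big(1,\frac{|\tau|\log\ell}R\Big)\ll\log(1+|\tau|).
\end{equation}
Let $\nu(k)=\prod_{\ell\mid k}(1+|\lambda(\ell)|)$. Rankin--Selberg theory for the symmetric square lift \cite{GJ} shows that $\sum_\ell\lambda(\ell)^4\ell^{-1-\varepsilon}$ converges. Hence
\begin{equation}\label{fourth}
\sumf_{k\leqslant x}\nu(k)^4\ll_\varepsilon x^{1+\varepsilon}.
\end{equation}
We quote two more results, from \cite[Theorem 01]{HT} and \cite[Theorem 3]{HB95}. The second is stated with a weaker dependence on $H$ than in the original.

\begin{lem}[Hall--Tenenbaum]\label{lem:HT}
Let $g\geqslant0$ be multiplicative and supported on squarefree integers, with $\sum_{\ell\leqslant x}g(\ell)\log\ell\leqslant Ax$ for all $x$. Then, for $x\geqslant2$,
\[
\sum_{n\leqslant x}g(n)\leqslant(A+1)\frac x{\log x}\sum_{n\leqslant x}\frac{g(n)}n.
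\]
\end{lem}

\begin{lem}[Heath-Brown]\label{lem:HB}
Let $Q,H\geqslant1$ and $\frac12\leqslant\sigma\leqslant1$. The number of real primitive characters $\chi$ of conductor at most $Q$ for which $L(s,\chi)$ has a zero with $\Re s\geqslant\sigma$ and $|\Im s|\leqslant H$ is $\ll_\varepsilon H^2Q^{3(1-\sigma)/(2-\sigma)+\varepsilon}$.
\end{lem}

\section{Large sieve over primes}\label{sec:sieve}

We prove Theorem \ref{thm:sieve} in its dual form, with coefficients $c_p$ on the primes. Write $\|c\|^2=\sum|c_p|^2$.

\subsection{A theta relation}

For $x>0$ define
\begin{equation}
\vartheta(x)=\sum_{j\geqslant1}e^{-\pi x^2j^4},\qquad u(x)=x^{-1/2}\int_0^\infty e^{-\pi v^4}dv-\vartheta(x).
\end{equation}
Comparing the sum with an integral gives $0<u(x)<1$. The Mellin transform of $\vartheta$ is $\frac12\pi^{-s/2}\Gamma(\frac s2)\zeta(2s)$. Moving to $\Re s=-1$, we see that $u(x)-\frac12$ and its images under the powers of $x\frac d{dx}$ are $O(x)$ as $x\to0$. Therefore, for $0\leqslant k\leqslant3$,
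\begin{equation}\label{u}
u(x)\asymp\min(1,x^{-1/2}),\qquad \Big(x\frac d{dx}\Big)^ku(x)\ll1,\qquad \Big(x\frac d{dx}\Big)^k\vartheta(x)\ll e^{-x^2},
\end{equation}
the last bound being for $x\geqslant1$. We use the following kernel, in both of its forms:
\begin{equation}\label{G}
G_M(n,D):=\frac1M\vartheta\Big(\frac nM\Big)-\frac1{\sqrt D}\vartheta\Big(\frac{nM}D\Big)
=\frac1{\sqrt D}u\Big(\frac{nM}D\Big)-\frac1Mu\Big(\frac nM\Big).
\end{equation}

\begin{lem}\label{lem:theta}
Let $Y$ be large and $Y\leqslant M\leqslant Y^{3/2}$. Let $c$ be supported on primes of $(Y,Y^{5/4}]$ lying in one class modulo $4$. Then
\begin{equation}
\sumf_n\sum_{p,p'}c_p\overline{c_{p'}}\,\chi_p\chi_{p'}(n)\,G_M(n,pp')\leqslant\|c\|^2.
\end{equation}
\end{lem}

\begin{proof}
If $p=p'$, the sum over $n$ is at most $M^{-1}\sum_{m\geqslant1}e^{-\pi m^2/M^2}\leqslant\frac12$. If $p\neq p'$, the character $\chi=\chi_p\chi_{p'}$ is real, even and primitive modulo $D=pp'$. Poisson summation gives
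\[
\frac1M\sum_{m\geqslant1}\chi(m)e^{-\pi(m/M)^2}=\frac1{\sqrt D}\sum_{m\geqslant1}\chi(m)e^{-\pi(mM/D)^2}.
\]
Write $m=nj^2$ with $n$ squarefree. We have $\chi(m)=\chi(n)$ unless $(j,D)>1$, and in that case $m>Y^2$. Both $M$ and $D/M$ are at most $Y^{3/2}$, so that $\sum^\flat\chi(n)G_M(n,D)\ll e^{-Y}$. The terms $p\neq p'$ thus contribute $O(Y^{5/4}e^{-Y}\|c\|^2)$.
\end{proof}

\textit{Remark.} The cancellation between the two terms in $x^{-1/2}$, which gives \eqref{G}, already plays a role in \cite{HB95}. Here we also use the positivity of the remainder $u$. Subtracting a Fourier transform in order to control signs is in the spirit of \cite{CG}.

\subsection{Separation of variables}

\begin{lem}\label{lem:sep}
Let $p$ run over a finite set. Let $\sigma_p\in[0,\Delta]$, $x_{n,p}\in\R$ and $b_n\geqslant0$, and assume that $\sum_nb_n|\sum_pc_px_{n,p}|^2\leqslant B\|c\|^2$ for all $c$. Let $H\geqslant4\Delta$, and let $h_n$ be smooth functions such that $h_n^{(k)}\ll b_nH^{-k}$ on $[-H,H]$ for $k=1,2,3$. Then
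\begin{equation}
\sum_n\sum_{p,p'}c_p\overline{c_{p'}}\,x_{n,p}x_{n,p'}\big(h_n(\sigma_p+\sigma_{p'})-h_n(0)\big)\ll\frac\Delta HB\|c\|^2.
\end{equation}
\end{lem}

\begin{proof}
Multiply $h_n'$ by a smooth cutoff at scale $H$ and apply Fourier inversion. For $|s|\leqslant H/2$ this gives $h_n'(s)=\int\eta_n(\xi)e^{i\xi s}d\xi$, with $\eta_n(\xi)\ll b_n(1+H|\xi|)^{-2}$. Put $e_\xi(\sigma)=\int_0^\sigma e^{i\xi v}dv$, so that $|e_\xi(\sigma_p)|\leqslant\Delta$. Then
\[
h_n(\sigma_p+\sigma_{p'})-h_n(0)=\int\eta_n(\xi)\big(e_\xi(\sigma_p)e^{i\xi\sigma_{p'}}+e_\xi(\sigma_{p'})\big)d\xi.
\]
For fixed $\xi$, absorb the factors depending on $p$ and $p'$ into the coefficients and apply Cauchy--Schwarz in $n$. The result is $\ll\Delta B\|c\|^2(1+H|\xi|)^{-2}$, and it remains to integrate over $\xi$.
\end{proof}

\subsection{Short ranges}

\begin{prop}\label{prop:short}
For $Y,N\geqslant1$,
\begin{equation}
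\sumf_{n\leqslant N}\bigg|\sum_{Y<p\leqslant eY}c_p\chi_p(n)\bigg|^2\ll Y\Big(1+\frac NY\Big)^4\|c\|^2.
\end{equation}
\end{prop}

\begin{proof}
The trivial bound $O(NY\|c\|^2)$ suffices if $Y$ is bounded or $N>Y^{4/3}$. Otherwise, after splitting the range, we may assume that $c$ is supported on one class modulo $4$ in $(Y,Ye^\delta]$, for a small absolute $\delta$. Let $A_0$ be a large absolute constant, $A=\max(A_0,N/Y)$ and $M=AY$. With $x=n/Y$, put
\[
h_n(s)=Y\,G_M(n,Y^2e^s)=e^{-s/2}u(Axe^{-s})-\frac{u(x/A)}A=\frac{\vartheta(x/A)}A-e^{-s/2}\vartheta(Axe^{-s})
\]
and $b_n=h_n(0)$. By \eqref{u}, the first expression gives $b_n\gg\min(1,(Ax)^{-1/2})$ for $x\leqslant1$, and the second gives $b_n\gg A^{-1}e^{-\pi x^2/A^2}$ for $x\geqslant1$. To bound derivatives we use the first expression if $Ax\leqslant e$ and the second otherwise. We find
\[
h_n^{(k)}(s)\ll e^{-(Ax)^2/10}\ll b_n\qquad(|s|\leqslant1,\ k=1,2,3),
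\]
uniformly in $A\geqslant A_0$.

Let $B<\infty$ be the norm of the form $\sum^\flat b_n|\sum_pc_p\chi_p(n)|^2$. Combine Lemma \ref{lem:theta} with Lemma \ref{lem:sep}, taking $\sigma_p=\log(p/Y)$, $\Delta=\delta$ and $H=1$. This gives $B\leqslant Y+O(\delta B)$, hence $B\ll Y$ for $\delta$ small enough. Since $b_n\gg1/A$ for $n\leqslant M$, the sum in the statement is $\ll AY\|c\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}

Let $0<\delta\leqslant\frac1{48}$, to be chosen. The implied constants are independent of $\delta$ until that choice is made. Let $J>0$ and $Y\geqslant e^{4J}$. For $c$ supported on one class modulo $4$ in $(Y,Ye^{\delta J}]$, put
\[
A(n)=\sum_p\frac{c_p\chi_p(n)}{\sqrt p}.
\]
Cutting the range into at most $1+J$ short ones, Proposition \ref{prop:short} gives for every $L\geqslant1$
\begin{equation}\label{crude}
\sumf_{n\leqslant L}|A(n)|^2\ll(1+J)(1+L/Y)^4\|c\|^2.
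\end{equation}
Let $\cB(J)$ be the least constant such that $\sum^\flat_{n\leqslant Ye^{-J}}|A(n)|^2\leqslant\cB(J)\|c\|^2$ for all such $Y$ and $c$. By \eqref{crude} we have $\cB(J)\ll1+J$. We claim that for large $J$,
\begin{equation}\label{rec}
\cB(J)\leqslant C+C\delta\,\cB(J/2).
\end{equation}

Put $N'=Ye^{-J/2}$. Apply Lemma \ref{lem:theta} with $M=Ye^{vJ}$, where $\frac23\leqslant v\leqslant1$. We use the second form of \eqref{G} for $n\leqslant N'$ and the first form for $n>N'$. The terms $M^{-1}\vartheta(n/M)$ with $n>N'$ contribute a non-negative amount, and we drop them. By \eqref{crude} applied to $c_p\sqrt p$, the terms $M^{-1}u(n/M)$ with $n\leqslant N'$ contribute $\ll JYe^{\delta J}M^{-1}\|c\|^2\ll\|c\|^2$.

Now average over $v$ against a fixed smooth probability density $\varphi$ supported in $[\frac23,1]$. With $\sigma_p=\log(p/Y)$, we obtain
\begin{equation}\label{avg}
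\sumf_n\sum_{p,p'}c_p\overline{c_{p'}}\,\frac{\chi_p\chi_{p'}(n)}{\sqrt{pp'}}\,h_n(\sigma_p+\sigma_{p'})\leqslant C\|c\|^2,
\end{equation}
where
\[
h_n(s)=\int\varphi(v)\,u\Big(\frac{ne^{vJ-s}}Y\Big)dv\quad(n\leqslant N'),\qquad
h_n(s)=-\int\varphi(v)\,\vartheta\Big(\frac{ne^{vJ-s}}Y\Big)dv\quad(n>N').
\]
A change of variable moves each derivative in $s$ onto $\varphi$, with a factor $J^{-1}$. If $n>N'$ and $|s|\leqslant J/12$, the argument of $\vartheta$ is at least $e^{J/12}n/N'$. Hence $h_n^{(k)}(s)\ll b_nJ^{-k}$ for $0\leqslant k\leqslant3$ and $|s|\leqslant J/12$, where
\[
b_n=1\quad(n\leqslant N'),\qquad b_n=e^{-J}(N'/n)^5\quad(n>N').
\]
Cutting the range of $p$ at $Ye^{\delta J/2}$ for the first sum below, and using \eqref{crude} dyadically for the second, we get
\[
\sumf_{n\leqslant N'}b_n|A(n)|^2\leqslant2\cB(J/2)\|c\|^2,\qquad\sumf_{n>N'}b_n|A(n)|^2\ll\|c\|^2.
\]
Lemma \ref{lem:sep}, with $\Delta=\delta J$ and $H=J/12$, therefore turns \eqref{avg} into
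\[
\sumf_{n\leqslant N'}h_n(0)|A(n)|^2\ll\big(1+\delta\,\cB(J/2)\big)\|c\|^2.
\]
In this range $h_n(0)\geqslant0$. For $n\leqslant Ye^{-J}$ the argument of $u$ is at most $1$, so that $h_n(0)\gg1$. This proves \eqref{rec}.

Choose $\delta$ with $C\delta\leqslant\frac12$. Iterating \eqref{rec} shows that $\cB$ is bounded. Given $1\leqslant N<Y$, take $J=\frac14\log(Y/N)$. The interval $(Y,Y^2/N]$ is covered by $O(1)$ intervals $(Y',Y'e^{\delta J}]$ with $Y'\geqslant Y\geqslant e^{4J}$ and $N\leqslant Y'e^{-J}$. The theorem follows by duality. \qed

\section{Factorization}\label{sec:fact}

Let $X$ be large and $T=\log X$. Fix a nonzero smooth function $0\leqslant\phi\leqslant1$ supported in $[1,2]$, and write
\begin{equation}
\av{f}=\sum_{p\in\cC}\phi\Big(\frac{\log p}T\Big)\frac{f(p)}p.
\end{equation}
By the prime number theorem in progressions, $\av1\geqslant\mu$ for a constant $\mu>0$. The letters $R$, $R'$ and $J$ now denote powers of two, at least $1$.

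\subsection{Decomposition of the weight}

Choose a real function $\Psi$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[4,\infty)$, such that $|\Psi^{(k)}|\leqslant C^{k+1}(k!)^{4/3}$ for all $k$, see \cite[\S1.3--1.4]{Hor}. Put
\[
w_R(r)=(r+c_0)\Big(\Psi\Big(\frac rR\Big)-\Psi\Big(\frac r{2R}\Big)\Big),\qquad w_*(r)=w(r)-(r+c_0)\Psi(r).
\]
Then $w=w_*+\sum_Rw_R$, and $w_R$ is supported in $[2R,8R]$. Integrating by parts a number of times proportional to $|\tau|^{3/4}$, we get
\begin{equation}\label{gR}
w_R(r)=R\int g_R(\tau)e^{i\tau r/R}d\tau,\qquad g_R(\tau)\ll\exp(-c|\tau|^{3/4}).
\end{equation}
We cut $w_*$ further into $v_0(r)=w_*(r)\Psi(r+2)$ and $v_j(r)=w_*(r)(\Psi(r+j+2)-\Psi(r+j+1))$ for $j\geqslant1$. The function $v_j$ vanishes for $r\leqslant-j$. The bounds following \eqref{afe} give
\begin{equation}\label{vj}
v_j(r)=\int\widehat v_j(t)e^{itr}dt,\qquad\widehat v_j(t)\ll_Ae^{-Aj}(1+|t|)^{-A}.
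\end{equation}
Let $B_R(p)$ and $B_*(p)$ be the sums obtained from \eqref{afe} on replacing $w$ by $w_R$ and by $w_*$. For $p\in\cC$ with $p\leqslant X^2$ we have
\begin{equation}\label{dec}
\tfrac12L'\big(\tfrac12,\pi\otimes\chi_p\big)=B_*(p)+\sum_{R\leqslant T}B_R(p).
\end{equation}

\subsection{Square roots}

Call an integer \emph{$y$-rough} if all its prime factors exceed $y$. For $1\leqslant y\leqslant X$ and $N>0$, put $Z=\max(N,X)$ and
\begin{align*}
F_y(t)&=\prod_{\ell\leqslant y}L_\ell(\tfrac12+it), &
V_{y,N}(t)&=\sumf_{\substack{n\leqslant N\\ n\ y\text{-rough}}}\frac{\lambda(n)\chi_p(n)}{2^{\omega(n)}n^{1/2+it}},\\
E_{y,N}(t)&=\prod_{y<\ell\leqslant Z}L_\ell(\tfrac12+it)\Big(1+\frac{\lambda(\ell)\chi_p(\ell)}{2\ell^{1/2+it}}\Big)^{-2}, &
W_{y,N}(t)&=E_{y,N}(t)V_{y,N}(t)^2,
\end{align*}
where $\omega(n)$ is the number of prime factors of $n$. All four depend on $p$.

\begin{lem}\label{lem:id}
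Let $v(r)=\int\widehat v(t)e^{itr}dt$ with $\widehat v$ integrable, and assume that $v(r)=0$ for $r<\log(p/N)$. Then
\begin{equation}
\sum_n\frac{\lambda(n)\chi_p(n)}{\sqrt n}\,v\Big(\log\frac pn\Big)=\int\widehat v(t)\,p^{it}F_y(t)W_{y,N}(t)\,dt.
\end{equation}
If $n$ is restricted to $y$-rough integers, the same holds without the factor $F_y(t)$.
\end{lem}

\begin{proof}
By \eqref{KS}, the finite products $F_y$ and $E_{y,N}$ expand into absolutely convergent Dirichlet series. The polynomial $V_{y,N}$ is the truncation at $N$ of $\prod_{y<\ell\leqslant Z}(1+\frac12\lambda(\ell)\chi_p(\ell)\ell^{-1/2-it})$. So for $n\leqslant N$ the coefficient of $n^{-1/2-it}$ in $F_yW_{y,N}$ is $\lambda(n)\chi_p(n)$. In $W_{y,N}$ it is the same if $n$ is $y$-rough, and zero otherwise. Integrate term by term. The terms $n>N$ vanish by the assumption on $v$.
\end{proof}

\begin{lem}\label{lem:E}
Let $R'\leqslant R\leqslant T$ and $y=e^{R'/4}$. Uniformly in $N$, $p$ and $\tau\in\R$,
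\begin{equation}
E_{y,N}(\tau/R)\ll(R'/R)^{1/4}(1+|\tau|)^C.
\end{equation}
\end{lem}

\begin{proof}
Let $t=\tau/R$ and expand the logarithm of each factor. The linear terms cancel. By \eqref{KS}, the terms of degree at least three and the primes dividing $pq$ contribute $O(1)$. Thus
\[
\log|E_{y,N}(t)|=\sum_{y<\ell\leqslant Z}\Big(\frac34\lambda(\ell)^2-1\Big)\frac{\cos(2t\log\ell)}\ell+O(1).
\]
By \eqref{pnt} and \eqref{min}, the primes up to $e^R\leqslant Z$ contribute $-\frac14\log(R/R')+O(\log(2+|\tau|))$. Let $U=R(1+|\tau|)$. The primes in $(e^R,e^U]$ contribute $O(\log(2+|\tau|))$. If $Z>e^U$, partial summation with \eqref{pnt} shows that the remaining primes contribute
\[
-\frac14\int_U^{\log Z}\frac{\cos2tv}v\,dv+O\Big(1+\frac{|t|}U\Big).
\]
This is bounded above, because $|t|\leqslant U$ and the integral is bounded below by an absolute constant.
\end{proof}

\subsection{Mean values}

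We need truncation points which are locally constant in $p$. Define
\begin{equation}
N_J=N_J(p)=\exp\Big(J\Big\lceil\frac{\log p}J\Big\rceil-2J\Big),\qquad\text{so that}\qquad pe^{-2J}\leqslant N_J<pe^{-J}.
\end{equation}
Call \emph{$J$-window} an interval $(Y,Ye^J]$ where $\log Y$ is a multiple of $J$. On it $N_J=Ye^{-J}$, and $N_{2J}$ is constant and smaller than $N_J$. Lemma \ref{lem:id} applies to $w_R$ with $N=N_R$, and to $v_j$ with $N=e^{j+2}N_1$.

Call \emph{$y$-polynomial} a function $\Phi(p)=\sum^\flat_{k\leqslant y^2}\Phi_k\chi_p(k)$, supported on integers $k$ with no prime factor larger than $y$. Put $\|\Phi\|^2=\sum|\Phi_k|^2$.

\begin{prop}\label{prop:W}
Let $R'\leqslant R\leqslant T$ and $y=e^{R'/4}$. For every $y$-polynomial $\Phi$ and every $\tau\in\R$,
\begin{equation}\label{W1}
\av{|\Phi|^2\,|W_{y,N_R}(\tau/R)|}\ll(1+|\tau|)^C(T/R)^{1/3}\|\Phi\|^2.
\end{equation}
For $y=e^{1/4}$ and $j\geqslant0$,
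\begin{equation}\label{W2}
\av{|W_{y,e^{j+2}N_1}(\tau)|}\ll e^{5j}(1+|\tau|)^CT^{1/3}.
\end{equation}
\end{prop}

\begin{proof}
Let $g(n)=\lambda(n)^24^{-\omega(n)}$ for $n$ squarefree and $y$-rough, and $g(n)=0$ otherwise. By \eqref{pnt} and Lemma \ref{lem:HT}, for $x\geqslant X^{1/2}$,
\begin{equation}\label{g}
\sum_{n\leqslant x}\frac{g(n)}n\ll\Big(\frac{\log x}{R'}\Big)^{1/4},\qquad
\sum_{x<n\leqslant ex}\frac{g(n)}n\ll\frac1T\Big(\frac T{R'}\Big)^{1/4}.
\end{equation}
Write $V_{y,N_R}=\sum_{R\leqslant J\leqslant2T}V^J$, where $V^J$ collects the terms with $N_{2J}<n\leqslant N_J$. On a $J$-window the coefficients of $V^J$ do not depend on $p$, and the sum of their squared moduli is
\[
\ll\frac JT\Big(\frac T{R'}\Big)^{1/4}.
\]
Indeed, this follows from the second bound in \eqref{g} if $J\leqslant T/8$, and from the first otherwise.

The polynomials $\Phi$ and $V^J$ involve disjoint sets of primes. Their product is therefore supported on squarefree integers, and the norms of the coefficients multiply. Its length is at most $y^2N_J\leqslant Ye^{-J/2}$, so Theorem \ref{thm:sieve} applies to each half of the window. There are $O(T/J)$ windows meeting $(X,X^2]$. Hence
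\[
\av{|\Phi V^J|^2}\ll(T/R')^{1/4}\|\Phi\|^2,\qquad
\av{|\Phi V_{y,N_R}|^2}\ll(T/R')^{1/4}\log^2(2T/R)\,\|\Phi\|^2.
\]
Multiplying by the bound of Lemma \ref{lem:E} gives \eqref{W1}.

For \eqref{W2} take $R=R'=1$ and $\Phi=1$. There is one more block, $N_1<n\leqslant e^{j+2}N_1$. By \eqref{g} and the dual of Proposition \ref{prop:short}, its mean square receives $O((j+1)e^{4j}T^{-3/4})$ from each of the $O(T)$ windows. We conclude as before.
\end{proof}

\section{Mollification}\label{sec:moll}

Let $0<\theta<\frac14$ and $K\geqslant1$ be constants to be chosen, with $X$ large in terms of both. Any dependence on them is indicated by a subscript. Let $R_0$ be the power of two in $(\theta T/2,\theta T]$ and let $z=e^{R_0/4}$. Our mollifier is the inverse of the Euler product $F=F_z(0)$, which is positive. We shall compare $L'(\frac12,\pi\otimes\chi_p)/(2F)$ with
\begin{equation}\label{M}
\cM(p)=\sum_{n\ z\text{-rough}}\frac{\lambda(n)\chi_p(n)}{\sqrt n}\,h\Big(\log\frac pn\Big),\qquad h(r)=\sum_{R\geqslant R_0}w_R(r)=(r+c_0)\Psi\Big(\frac r{R_0}\Big).
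\end{equation}
Only integers $n\leqslant pX^{-\theta}$ occur. By \eqref{gR} and Lemma \ref{lem:id}, for $p\leqslant X^2$,
\begin{equation}\label{Mint}
\cM(p)=\sum_{R_0\leqslant R\leqslant T}R\int g_R(\tau)\,p^{i\tau/R}\,W_{z,N_R}(\tau/R)\,d\tau.
\end{equation}

\subsection{The exceptional set}

For $0\leqslant m\leqslant\log_2R_0$, let $R_m=2^{-m}R_0$ and $y_m=e^{R_m/4}$. Thus $y_0=z$, and the last $y_m$ is less than $2$. Put
\[
P_m=\sum_{y_m<\ell\leqslant z}\frac{\lambda(\ell)\chi_p(\ell)}{\sqrt\ell},\qquad
D_m(\tau)=\sum_{\ell\leqslant y_m}\frac{\lambda(\ell)\chi_p(\ell)}{\sqrt\ell}\big(\ell^{-i\tau/R_m}-1\big).
\]
All these sums are controlled by the single quantity
\begin{equation}
\Omega(p)=\sum_m(1+m)^{-5/4}\bigg(\frac{P_m^4}{(1+m)^2}+\int\frac{|D_m(\tau)|^4+|D_m'(\tau)|^4}{1+\tau^2}\,d\tau\bigg).
\end{equation}
Let $\cG$ be the set of primes $p\in\cC\cap(X,X^2]$ with $\Omega(p)\leqslant K$.

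\begin{prop}\label{prop:exc}
We have $\av{\Omega\,|\cM|}\ll T$, uniformly in $\theta$.
\end{prop}

\begin{proof}
For a $z$-polynomial $\Phi$, \eqref{Mint} and \eqref{W1} give
\[
\av{|\Phi|^2|\cM|}\ll\sum_{R\leqslant T}R\,(T/R)^{1/3}\|\Phi\|^2\ll T\|\Phi\|^2.
\]
Since $\chi_p(\ell)^2=1$ for $\ell\leqslant z$, the square $\Phi$ of a sum $\sum_{\ell\leqslant z}a_\ell\chi_p(\ell)$ is a $z$-polynomial, with $\|\Phi\|^2\leqslant3(\sum|a_\ell|^2)^2$. By \eqref{pnt} and \eqref{min}, the sum $\sum|a_\ell|^2$ is $O(1+m)$ for $P_m$, it is $O(\log(1+|\tau|))$ for $D_m(\tau)$, and it is $O(1)$ for $D_m'(\tau)$. The claim follows on integrating over $\tau$ and summing over $m$.
\end{proof}

\begin{lem}\label{lem:F}
For $p\in\cG$, all $m$ and all $\tau\in\R$,
\begin{align}
\log F_{y_m}(\tau/R_m)-\log F_{y_m}(0)&\ll_K(1+m)^{5/16}|\tau|^{1/2},\label{F1}\\
F_{y_m}(0)/F&=2^{m/2}\exp\big(O_K\big((1+m)^{13/16}\big)\big).\label{F2}
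\end{align}
\end{lem}

\begin{proof}
By \eqref{KS} and \eqref{min}, the left side of \eqref{F1} is $D_m(\tau)+O(\log(1+|\tau|))$. For $|\tau|\leqslant1$ we write $D_m(\tau)=\int_0^\tau D_m'$. For $|\tau|>1$ we use $|D_m(\tau)|\leqslant\int_\tau^{\tau+1}(|D_m|+|D_m'|)$. In both cases H\"older's inequality and the bound $\Omega(p)\leqslant K$ give $D_m(\tau)\ll K^{1/4}(1+m)^{5/16}|\tau|^{1/2}$. This proves \eqref{F1}.

Next, \eqref{KS} and \eqref{pnt} give
\[
\log\frac F{F_{y_m}(0)}=P_m+\sum_{y_m<\ell\leqslant z}\frac{\lambda(\ell)^2-2}{2\ell}+O(1)=P_m-\frac m2\log2+O(1).
\]
Since $P_m^4\leqslant K(1+m)^{13/4}$, we get \eqref{F2}.
\end{proof}

For the last value of $m$ the product $F_{y_m}$ is empty, so that \eqref{F2} reads
\begin{equation}\label{Fsize}
F=R_0^{-1/2}\exp\big(O_K\big((\log T)^{13/16}\big)\big)\qquad(p\in\cG).
\end{equation}

\subsection{Approximation of the derivative}

\begin{prop}\label{prop:approx}
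We have
\begin{equation}
\av{\one_\cG\,\Big|\frac{L'(\frac12,\pi\otimes\chi_p)}{2F}-\cM\Big|}\ll_K\theta^{1/2}T+T^{14/15}.
\end{equation}
\end{prop}

\begin{proof}
We treat the terms of \eqref{dec} in three groups.

$\bullet$ Let $R_0\leqslant R\leqslant T$ and apply Lemma \ref{lem:id} with $y=z$. The difference between $B_R/F$ and the corresponding term of \eqref{Mint} is
\[
R\int g_R(\tau)\,p^{i\tau/R}\Big(\frac{F_z(\tau/R)}{F_z(0)}-1\Big)W_{z,N_R}(\tau/R)\,d\tau.
\]
By \eqref{F1} with $m=0$, on $\cG$ the factor in parentheses is $\ll_K(R_0/R)^{1/2}\exp(C_K|\tau|^{1/2})$. By \eqref{gR} and \eqref{W1}, these differences contribute in total
\[
\ll_K\sum_{R\leqslant T}R\,(R_0/R)^{1/2}(T/R)^{1/3}\ll\theta^{1/2}T.
\]

$\bullet$ Let $R=R_m$ with $m\geqslant1$ and apply Lemma \ref{lem:id} with $y=y_m$. We have $A|\tau|^{1/2}\leqslant\frac c2|\tau|^{3/4}+O(A^3)$ for every $A>0$. On $\cG$, Lemma \ref{lem:F} and \eqref{gR} therefore give
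\[
\frac{|g_R(\tau)F_{y_m}(\tau/R)|}F\ll2^{m/2}\exp\Big(C_Km^{15/16}-\frac c2|\tau|^{3/4}\Big)\ll_K2^{3m/5}\exp\Big(-\frac c2|\tau|^{3/4}\Big).
\]
It follows from \eqref{W1} that
\[
\av{\one_\cG\,|B_R|/F}\ll_K2^{3m/5}R\,(T/R)^{1/3}\leqslant2^{-m/15}\theta^{2/3}T.
\]
The sum over $m$ is $O_K(\theta^{2/3}T)$.

$\bullet$ Finally, apply Lemma \ref{lem:id} to each $v_j$ with $y=e^{1/4}$, for which $F_y=1$. By \eqref{vj} and \eqref{W2} we have $\av{|B_*|}\ll T^{1/3}$. On $\cG$, \eqref{Fsize} gives $1/F\ll_KT^{3/5}$. This term thus contributes $O_K(T^{14/15})$.
\end{proof}

\section{Moments and non-vanishing}\label{sec:moments}

\subsection{Computation of moments}

In \eqref{M} write $n=kj^2$ with $k$ squarefree. As $n<p$, we have $\chi_p(n)=\chi_p(k)$. All prime factors of $k$ and $j$ lie in $(z,X^2]$, and $k\leqslant X^2$ has $O_\theta(1)$ of them. For such $k$, and with $j$ so restricted, \eqref{KS} and \eqref{pnt} give
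\begin{equation}\label{kernel}
\sum_j\frac{|\lambda(kj^2)|}j\ll_\theta\nu(k)\prod_{z<\ell\leqslant X^2}\Big(1+O\Big(\frac{1+\lambda(\ell)^2}\ell\Big)\Big)\ll_\theta\nu(k).
\end{equation}

\begin{prop}\label{prop:second}
We have $\av{\cM^2}\ll_\theta T^2$.
\end{prop}

\begin{proof}
There are $O_\theta(1)$ values of $R$ between $R_0$ and $T$, each with $O_\theta(1)$ windows. Fix one of each, restrict the sum to $n\leqslant N_R$, and separate $p$ from $n$ by \eqref{gR}. By \eqref{kernel}, the resulting coefficient of $\chi_p(k)$ is $\ll_\theta T\nu(k)k^{-1/2}$, uniformly in $\tau$. The sum of $\nu(k)^2/k$ over squarefree $z$-rough $k\leqslant X^2$ is $O_\theta(1)$ by \eqref{pnt}. We conclude by Minkowski's inequality and Theorem \ref{thm:sieve}.
\end{proof}

As in the work on Dirichlet $L$-functions of prime conductor \cite{Jut,BP}, the first moment rests on an average bound for real character sums over primes. Small conductors do not occur here, because $k$ is rough.

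\begin{prop}\label{prop:first}
We have $\av\cM=\av{\log p}+O_\theta(1)$.
\end{prop}

\begin{proof}
By \eqref{gR}, the terms of $\cM(p)$ with $k=1$ add up to
\[
\sum_{R_0\leqslant R\leqslant T}R\int g_R(\tau)\,p^{i\tau/R}\prod_{z<\ell\leqslant X^2}\sum_{a\geqslant0}\frac{\lambda(\ell^{2a})}{\ell^{a(1+2i\tau/R)}}\,d\tau.
\]
The product is $O_\theta(1)$. By \eqref{KS}, its logarithm is $\sum(\lambda(\ell)^2-1)\ell^{-1-2i\tau/R}+O(z^{-1/2})$, which is $O_\theta((1+|\tau|)/T)$ by \eqref{pnt} and partial summation. So the product is $1+O_\theta((1+|\tau|)/T)$, and these terms equal
\[
h(\log p)+O_\theta(1)=\log p+O_\theta(1).
\]

Now let $k>1$, so that $k>z\geqslant X^{\theta/8}$. The indicator function of $\cC$ is a linear combination of the symbols $(\frac dp)$, where $d$ runs over the positive and negative squarefree integers composed of primes of $S$. We have $(\frac{dk}p)=\chi(p)$, where $\chi=\chi_{d,k}$ is the primitive character attached to $\Q(\sqrt{dk})$. It is real and non-principal, its conductor is $O(k)$, and for fixed $d$ it determines $k$.

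After a smooth dyadic partition, the sum over $p$ attached to $n=kj^2$ splits into $O(T)$ sums
\begin{equation}\label{psum}
\frac1P\sum_p\chi(p)\,U\Big(\frac pP\Big)\log p,\qquad X\ll P\ll X^2,\quad k\ll PX^{-\theta}.
\end{equation}
Here $U$ is supported in $[\frac12,2]$, and each of its derivatives is bounded uniformly in all parameters. Let $\beta(\chi)$ be the maximum of $\frac12$ and of the real parts of the zeros of $L(s,\chi)$ with $|\Im s|\leqslant X^\varepsilon$. The explicit formula and the rapid decay of the Mellin transform of $U$ show that \eqref{psum} is $\ll_\varepsilon X^{2\varepsilon}P^{\beta(\chi)-1}$. This is uniform in $j$, so we may sum over $j$ by \eqref{kernel}.

Consider $Q<k\leqslant2Q$, where $X^{\theta/8}\ll Q\ll PX^{-\theta}$, and sort the values of $\beta(\chi)$ into intervals of length $1/T$. H\"older's inequality, \eqref{fourth} and Lemma \ref{lem:HB} give
\[
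\sumf_{Q<k\leqslant2Q}\frac{\nu(k)}{\sqrt k}P^{\beta(\chi_{d,k})-1}\ll_\varepsilon X^{O(\varepsilon)}\max_{1/2\leqslant\sigma\leqslant1}P^{\sigma-1}Q^{\kappa(\sigma)},\qquad
\kappa(\sigma)=\frac{9(1-\sigma)}{4(2-\sigma)}-\frac14.
\]
The function $\kappa$ is concave and its tangent at $\frac12$ is $1-\sigma$. For $\sigma\leqslant\frac{19}{20}$ the term in the maximum is therefore at most $(Q/P)^{1-\sigma}\ll X^{-\theta/20}$. For $\sigma\geqslant\frac{19}{20}$ we have $\kappa(\sigma)\leqslant-\frac18$, and the term is $\ll X^{-\theta/64}$. Taking $\varepsilon$ small in terms of $\theta$, the integers $k>1$ contribute $O_\theta(X^{-\theta/100})$ in total.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Recall that $\av1\geqslant\mu$. The constant in Proposition \ref{prop:exc} is independent of $\theta$, so we can first fix $K$ such that
\[
\av{(1-\one_\cG)|\cM|}\leqslant K^{-1}\av{\Omega\,|\cM|}\leqslant\tfrac14\mu T.
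\]
We then fix $\theta$ so small that the mean value in Proposition \ref{prop:approx} is at most $\frac14\mu T$ for large $X$. Let
\[
\cS=\Big\{p\in\cG\ :\ \frac{L'(\frac12,\pi\otimes\chi_p)}{2F}\geqslant\frac T4\Big\}.
\]
By the choice of $\theta$ we have $\av{\one_{\cG\setminus\cS}\,\cM}\leqslant\frac14T\av1+\frac14\mu T$. By Proposition \ref{prop:first} we have $\av\cM\geqslant T\av1-O(1)$. Subtracting, we find
\[
\av{\one_\cS\,\cM}\geqslant\tfrac14\mu T-O(1).
\]
Cauchy--Schwarz and Proposition \ref{prop:second} now yield
\[
\sum_{p\in\cS}\frac1p\geqslant\av{\one_\cS}\geqslant\frac{\av{\one_\cS\,\cM}^2}{\av{\cM^2}}\gg1.
\]
For $p\in\cS$, \eqref{Fsize} gives $L'(\frac12,\pi\otimes\chi_p)\geqslant\frac12TF\geqslant(\log p)^{1/2-\varepsilon}$ once $X$ is large. This proves the inequality of the theorem. The central value vanishes because the root number is $-1$, so the zero is simple. The density statement follows on taking $X=\sqrt x$. \qed

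\subsection{Proof of Theorem \ref{thm:ec}}

Let $\pi$ be the representation attached to $E$ by \cite{BCDT}, so that $\pi\otimes\chi_p$ is attached to $E^{(p^*)}$. Let $S$ consist of the primes dividing $2q$. Let $\cC$ be the class defined by $\chi_p(\ell)=1$ for $\ell\in S$ and $\chi_p(-1)=-\varepsilon(\pi)$. On $\cC$ the root number $\varepsilon(\pi)\chi_p(-q)$ equals $-1$. By Theorem \ref{thm:main}, the curve $E^{(p^*)}$ has analytic rank one for a set of primes of positive lower logarithmic density. For these primes, \cite{GZ} and \cite{Kol} show that the Mordell--Weil rank is one and that the Tate--Shafarevich group is finite. \qed

\end{document}
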